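\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Def}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title[The Jordan form of sparse random matrices at zero]{Sparse non-Hermitian random matrices: the Jordan form and the atom at zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

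\begin{abstract}
Let $A_n$ be an $n\times n$ matrix over an arbitrary field, whose entries are nonzero independently with probability $d/n$ and whose nonzero values are prescribed arbitrarily. For complex zero-one matrices, Sah, Sahasrabudhe and Sawhney proved that the eigenvalue distribution converges to a law $\mu_d$. This law has an atom at the origin, whose mass has remained unknown.

We determine this mass, and the asymptotic Jordan form of $A_n$ at the eigenvalue zero. For every $k$, the ratio $\rank(A_n^k)/n$ converges to the minimum $\rho_k(d)$ of an explicit function of $k$ variables. Jordan blocks of unbounded size occupy a vanishing fraction of the space, so that $A_n$ has $(\Lambda(d)+o(1))n$ nonzero eigenvalues, where $\Lambda=\lim_k\rho_k$. These limits depend neither on the field nor on the nonzero values.

As a consequence, $\mu_d(\{0\})=1-\Lambda(d)$. For $d=1+\eps$, the mass away from the origin is $2\eps^2+O(\eps^3)$, asymptotically half the relative size of the giant strongly connected component.
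\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues $z_1,\dots,z_n$ of a complex matrix $A$, repeated according to algebraic multiplicity, are recorded by the probability measure
\[
\mu^A=\frac1n\sum_{i=1}^n\delta_{z_i}.
\]
Suppose that the entries are i.i.d.\ Bernoulli variables of mean $d/n$. If $d\to\infty$ and $d/n\to0$, this measure obeys the circular law after rescaling \cite{RT}. If $d$ is fixed, it converges to a different law $\mu_d$ \cite{SSS}. The most visible feature of $\mu_d$ is an atom at the origin. To our knowledge, its mass has not been determined for any $d>1$.

For sparse symmetric matrices the atom at zero is the normalized corank, which was computed by Bordenave, Lelarge and Salez \cite{BLS}. Without symmetry the corank only counts the Jordan blocks at zero, whereas the atom depends on their sizes. One needs the ranks of all the powers of the matrix. One must also exclude a few very long blocks, which no fixed power can detect. In this article we do both, over every field.

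\subsection{The model}

\begin{Def}[Sparse matrix with prescribed weights]\label{def:model}
Fix $d>0$. For each $n>d$, let $\F=\F_n$ be a field, let $\Xi_n$ be a deterministic $n\times n$ matrix with entries in $\F\setminus\{0\}$, and let $B_n$ have i.i.d.\ Bernoulli entries of mean $d/n$. We set
\[
A_n=\Xi_n\odot B_n ,
\]
where $\odot$ is the entrywise product. The digraph $G=G_n$ has an edge $j\to i$ when $(A_n)_{ji}\ne0$.
\end{Def}

\subsection{Master equations at the origin}

Cook, Hachem, Najim and Renfrew \cite{CHNR1,CHNR2} describe the spectrum of a dense matrix with normalized variance profile $V$ through regularized Master Equations. These can be written as
\begin{equation}\label{eq:dense}
\frac1{r_i}=t+(V\widetilde r)_i+\frac{s^2}{t+(V^{\mathsf T}r)_i},
\end{equation}
together with the equations obtained by exchanging $(r,V)$ and $(\widetilde r,V^{\mathsf T})$. Here $s$ is the modulus of the spectral parameter and $t$ is a regularization. The idea that we take from \cite{CHNR2} is to read off the atom at zero from the way these equations degenerate as $s,t\downarrow0$. Under an indecomposability assumption they turn into Sinkhorn's equations, and there is no atom. For a profile with a large zero block, an atom appears and its mass matches a rank bound.

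We tie the two parameters together by setting $t=s^k$. Replace the two averages in \eqref{eq:dense} by sums over the out-neighbours and in-neighbours of a vertex $o$. Write $r_i\asymp s^{k-2a_i}$ and $\widetilde r_j\asymp s^{k-2b_j}$, and keep only the exponents. This gives
\begin{equation}\label{eq:heights}
a_o=\min(\alpha+1,\,k-\beta),\qquad \alpha=\max_{o\to i}a_i,\qquad \beta=\max_{j\to o}b_j,
\end{equation}
where an empty maximum is zero. Put
\[
g(x)=1-e^{-dx},\qquad g(\infty)=1 .
\]
If the exponents are independent, with $x_h=\PP(a\ge h)$ and $y_h=\PP(b\ge k+1-h)$, then \eqref{eq:heights} and its transpose become
\begin{equation}\label{eq:ME}
x_h=g(x_{h-1})e^{-dy_h},\qquad y_h=g(y_{h+1})e^{-dx_h},\qquad 1\le h\le k,
\end{equation}
with $x_0=y_{k+1}=\infty$. We call \eqref{eq:ME} the \emph{Master Equations of order $k$}.

This computation is only a guide. In the proofs $s$ is an indeterminate, the regularization is the relation $s^k=0$, and \eqref{eq:heights} is an identity between dimensions of vector spaces. This is why the field plays no role.

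\subsection{Contributions of this paper}

In Section \ref{sec:results} we recall what was known and state our results. Theorem \ref{th:rank} gives the rank of every power of $A_n$, Theorem \ref{th:mult} the algebraic multiplicity of zero, and Corollary \ref{cor:atom} the atom of $\mu_d$.

In Section \ref{sec:var} we study the variational problem that selects a solution of \eqref{eq:ME}, and we evaluate it in two cases.

In Section \ref{sec:rank} we prove Theorem \ref{th:rank}. The lower bound on the rank uses the scheme of Aizenman, Sims and Starr \cite{ASS} and the pinning method of Montanari \cite{Mon}. These were applied to the rank of a sparse matrix in \cite{CEGHR}, and with pins on both rows and columns in \cite{HMZ}. We carry them from a field to the ring $\F[s]/(s^k)$.

Finally, Section \ref{sec:long} rules out long Jordan blocks. We adapt the random walk with a sliding window of \cite{SSS}, which descends from the corank process of Costello and Vu \cite{CV}, to orders of vanishing of minors. Over a small field the usual anticoncentration estimates are too weak for this walk. We use instead the random lengths of certain paths of $G$, which supply random powers of $s$.

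\section{The eigenvalue zero: a reminder and the main results}\label{sec:results}

\subsection{Notational preliminaries}

We write $[n]=\{1,\dots,n\}$, and $A[W]$ for the principal submatrix of $A$ indexed by $W$. All dimensions are taken over $\F$. The order of vanishing at $s=0$ of an element of $\F(s)$ is denoted by $\ord$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the sizes of the Jordan blocks of $A$ at the eigenvalue zero, padded with zeros. Then
\[
\dim\ker A^k=\sum_i\min(\lambda_i,k),\qquad \mult(A):=\ord\det(s-A)=\sum_i\lambda_i .
\]
For $d>1$, let $p=p(d)$ be the positive solution of $g(p)=p$. We abbreviate ``with probability tending to one'' to w.h.p.

\subsection{Earlier results}

\begin{theo}[Sah, Sahasrabudhe and Sawhney {\cite[Theorem 1.1]{SSS}}]\label{th:SSS}
For every $d>0$ there is a probability measure $\mu_d$ on $\mathbb C$ such that $\mu^{B_n}\to\mu_d$ weakly in probability.
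\end{theo}

We use this theorem only in Corollary \ref{cor:atom}. One has $\mu_d=\delta_0$ for $d\le1$ \cite{SSS}. For $d>1$, Coste and Zhu \cite{CZ} recently showed that the support of $\mu_d$ has outer radius $\sqrt d$, so the atom has mass less than one.

Two lower bounds on this mass were available. The first is the normalized corank. The rank of a sparse matrix is asymptotically a matching number of Karp--Sipser type \cite{KS,BLS,GKSS}, and this holds over every field \cite{CEGHR,HMZ}. The second is $1-p^2$: the giant strongly connected component has $(p^2+o(1))n$ vertices \cite{Karp}, and all but $o(n)$ of the other vertices lie on no cycle. The cavity computation of Neri and Metz \cite[Appendix D]{NM} isolates an atom of this second mass. We shall see that the first bound is never sharp, and that the second is not sharp near $d=1$.

\subsection{The ranks of the powers}

For $a,b\ge0$, let
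\[
H(b\,|\,a)=\begin{cases}a-b+b\log(b/a)&\text{if } b<a,\\ 0&\text{if } b\ge a,\end{cases}
\]
with $H(0\,|\,a)=a$. For $x\in[0,\infty)^k$, set $x_0=\infty$ and $x_{k+1}=0$, and define
\begin{equation}\label{eq:rho}
\cH_k(x)=\sum_{h=0}^kH\big(x_{h+1}\,|\,g(x_h)\big),\qquad
\rho_k(d)=\inf_x\cH_k(x),\qquad \Lambda(d)=\inf_{k\ge1}\rho_k(d).
\end{equation}

\begin{prop}[The variational problem]\label{prop:var}\leavevmode
\begin{enumerate}
\item The equations \eqref{eq:ME} have a solution $(x,y)\in[0,1]^{2k}$ with $\cH_k(x)=\rho_k(d)$.
\item The sequence $\rho_k(d)$ is strictly decreasing. Its limit $\Lambda$ is nondecreasing in $d$, zero on $(0,1]$ and locally Lipschitz on $(1,\infty)$.
\item As $\eps\downarrow0$, we have $\Lambda(1+\eps)=2\eps^2+O(\eps^3)$.
\end{enumerate}
\end{prop}

This proposition is proved in Section \ref{sec:var}.

\begin{theo}[Ranks of powers]\label{th:rank}
Let $A_n$ be as in Definition \ref{def:model}. For every $k\ge1$,
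\[
\frac1n\rank(A_n^k)\xrightarrow[n\to\infty]{}\rho_k(d)\qquad\text{almost surely.}
\]
In particular, the number of Jordan blocks of size $k$ at zero, divided by $n$, converges to $\rho_{k-1}-2\rho_k+\rho_{k+1}$, where $\rho_0=1$.
\end{theo}

The proof is given in Section \ref{sec:rank}. The case $k=1$ is the known rank formula.

\subsection{The algebraic multiplicity and the atom}

\begin{theo}[Algebraic multiplicity]\label{th:mult}
Let $A_n$ be as in Definition \ref{def:model}. Then
\[
\frac1n\mult(A_n)\xrightarrow[n\to\infty]{}1-\Lambda(d)\qquad\text{in probability.}
\]
\end{theo}

\begin{coro}[The atom at zero]\label{cor:atom}
For every $d>0$, we have $\mu_d(\{0\})=1-\Lambda(d)$.
\end{coro}

Both statements are proved in Section \ref{sec:long}. Unlike Theorem \ref{th:rank}, Theorem \ref{th:mult} is obtained only in probability.

\begin{rem}
Since $p(1+\eps)^2=4\eps^2+O(\eps^3)$, about half of the eigenvalues of the giant strongly connected component vanish when $d$ is slightly larger than one.
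\end{rem}

\begin{rem}
When the weights are algebraically independent, the rank of a power depends only on the digraph and is given by a packing problem, see Poljak \cite{Pol}. Our theorems show that any other weights, fixed before $G$ is drawn, change the ranks and the multiplicity by $o(n)$. For instance, $B_n$ acting on $\F_2^n$ has $2^{(\Lambda(d)+o(1))n}$ periodic points w.h.p.
\end{rem}

\section{The variational problem and examples}\label{sec:var}

The function $H$ is continuous, nondecreasing in $a$ and nonincreasing in $b$. It is continuously differentiable for $a,b>0$, with $\partial_aH=(1-b/a)_+$ and $\partial_bH=\min(\log(b/a),0)$. For $x,y\in[0,1]^k$, with $x_0=y_{k+1}=\infty$, let
\[
\cB(x,y)=\sum_{h=0}^kg(x_h)g(y_{h+1})-d\sum_{h=1}^kx_hy_h .
\]
Let $\pi(y)=g(y)-dye^{-dy}$ be the probability that a Poisson variable of mean $dy$ is at least $2$. If $x_h=g(x_{h-1})e^{-dy_h}$ for all $h\in[k]$, substitution gives
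\begin{equation}\label{eq:BH}
\cB(x,y)=\cH_k(x)=g(x_k)+\sum_{h=1}^kg(x_{h-1})\pi(y_h).
\end{equation}

\subsection{Proof of Proposition \ref{prop:var}, parts (1) and (2)}

Replacing $x_h$ by $\min(x_h,g(x_{h-1}))$, successively for $h=1,\dots,k$, does not increase $\cH_k$. Hence the infimum is attained, and we may take a minimizer with $x_h\le g(x_{h-1})$ for all $h$.

Such a minimizer has no zero coordinate. Indeed, raising the first zero coordinate $x_h$ to $\eta>0$ changes $\cH_k$ by at most $-\eta+\eta\log(\eta/g(x_{h-1}))+d\eta$, which is negative for small $\eta$. It follows that no minimizer at all has $x_k=0$. Since $\cH_{k+1}(x,0)=\cH_k(x)$, we get $\rho_{k+1}<\rho_k$. Moreover, our minimizer is decreasing. Otherwise, if $x_h\ge x_{h-1}$, deleting $x_h$ and appending a zero would produce a minimizer with last coordinate zero.

Set $y_h=d^{-1}\log(g(x_{h-1})/x_h)\ge0$, so that the first half of \eqref{eq:ME} holds. The equation $\partial\cH_k/\partial x_h=0$ reads
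\[
-dy_h+\Big(1-\frac{x_{h+1}}{g(x_h)}\Big)de^{-dx_h}=0 .
\]
This is the second half of \eqref{eq:ME}, and it shows that $y_h\le1$. Part (1) is proved.

The function $\Lambda$ is nondecreasing because $g$ increases with $d$. For $d\le1$, the choice $x_h=g(x_{h-1})$ costs $g(x_k)$, which tends to zero. Now let $d>1$. The function $\rho_k$ is continuous in $d$. Its upper right derivative is at most the derivative of $\cH_k(x)$ in $d$ at our minimizer, which equals $\sum_hx_hy_h$. We bound this sum uniformly in $k$.

We have $\pi(y)\ge e^{-d}y^2/2$ on $[0,1]$, $x_h\le g(x_{h-1})$ and $\rho_k\le1$. So \eqref{eq:BH} gives $\sum_hx_hy_h^2\le2e^d$. Both $\cB$ and \eqref{eq:ME} are invariant under $(x_h,y_h)\mapsto(y_{k+1-h},x_{k+1-h})$, hence also $\sum_hx_h^2y_h\le2e^d$. As $x$ is decreasing,
\[
e^{dy_h}=\frac{g(x_{h-1})}{x_h}\ge\frac{g(x_h)}{x_h}\ge de^{-dx_h},
\]
that is, $x_h+y_h\ge(\log d)/d$. Therefore $\sum_hx_hy_h\le4de^d/\log d$. The functions $\rho_k$ are thus locally Lipschitz on $(1,\infty)$, uniformly in $k$, and so is $\Lambda$. \qed

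\subsection{Example: the first power}

For $k=1$, the equations are $x=e^{-dy}$ and $y=e^{-dx}$, and
\[
\rho_1(d)=\min_{0\le x\le1}\big(2-x+x\log x-e^{-dx}\big).
\]
This is the Karp--Sipser formula for the random bipartite graph. For $d>e$ the equations have three solutions, so the minimization cannot be dispensed with.

\subsection{Example: just above the threshold}

We prove Proposition \ref{prop:var}(3). Let $d=1+\eps$, so that $p=2\eps+O(\eps^2)$. On $[0,p]$, put $\Delta(x)=g(x)-x$ and $\psi(x)=2\Delta(x)/g(x)$, extended continuously to $x=0$. For small $\eps$ we have $0\le\Delta(x)\le\eps x$, $\psi(x)=2\eps-x+O(\eps^2)$ and $-2\le\psi'\le0$. Hence $\Phi(x)=\int_0^{\min(x,p)}\psi$ satisfies $\Phi(p)=2\eps^2+O(\eps^3)$. We use the bounds
\[
\frac{(a-b)^2}{2a}\le H(b\,|\,a)\le\frac{(a-b)^2}{2b}\qquad(b<a).
\]

Let $0<w\le x\le p$. We have $(\Delta+w)^2\ge4(1-2p)\Delta w+2pw^2$ and $g(x)\le p$, so
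\[
H(x-w\,|\,g(x))\ge(1-2p)\big(\psi(x)w+w^2\big)\ge(1-2p)\big(\Phi(x)-\Phi(x-w)\big).
\]
By monotonicity, $H(b\,|\,g(x))\ge(1-2p)(\Phi(x)-\Phi(b))$ for all $b\ge0$ and $x\in[0,\infty]$. Summing along any sequence gives $\Lambda\ge(1-2p)\Phi(p)$.

Conversely, the iterates of $g$ decrease from $1$ to $p$ at no cost. We follow them for a long time and then jump to a point just below $p$, at an arbitrarily small cost. Next we iterate $x\mapsto x-\Delta(x)$, which converges to zero. Each such step costs at most
\[
\frac{2\Delta(x)^2}{x-\Delta(x)}\le\frac{1+\eps}{1-\eps}\,\psi(x)\Delta(x)\le\frac{1+\eps}{1-\eps}\big(\Phi(x)-\Phi(x-\Delta(x))\big).
\]
The final jump to zero costs $g(x)$, which is arbitrarily small. Thus $\Lambda\le(1+O(\eps))\Phi(p)$. \qed

\section{The ranks of the powers}\label{sec:rank}

The integer $k$ is fixed throughout this section.

\subsection{The upper bound}

Let $\varphi_1,\dots,\varphi_k$ be functions from the edges of $G$ to $[0,1]$. For a vertex $v$ and $0\le h\le k$, put
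\[
c_h(v)=\max_{e,e'}\big(\varphi_h(e)-\varphi_{h+1}(e')\big)_+ ,
\]
where $e$ enters $v$ and $e'$ leaves $v$. For $h=0$ no edge $e$ is required and the first term is $1$. For $h=k$ no edge $e'$ is required and the second term is $0$. Then
\begin{equation}\label{eq:cert}
\rank(A_n^k)\le\sum_v\sum_{h=0}^kc_h(v).
\end{equation}
Indeed, if the rank is $r$, the Cauchy--Binet formula gives $r$ walks $v_0\to\dots\to v_k$ that occupy distinct vertices at each time. Along each walk, telescoping gives $\sum_hc_h(v_h)\ge1$.

\begin{lemma}\label{lem:upper}
We have $\limsup_n n^{-1}\E\rank(A_n^k)\le\rho_k(d)$.
\end{lemma}

\begin{proof}
Take $(x,y)$ from Proposition \ref{prop:var}(1). On any locally finite digraph, start from $X^0_h\equiv x_h$ and $Y^0_h\equiv y_h$. For an edge $e=(v\to w)$ and $h\in[k]$, define
\begin{align*}
X_h^{t+1}(e)&=\Big(1-\prod_{f\text{ enters }v}\big(1-X^t_{h-1}(f)\big)\Big)\prod_{f\ne e\text{ leaves }v}\big(1-Y^t_h(f)\big),\\
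Y_h^{t+1}(e)&=\Big(1-\prod_{f\text{ leaves }w}\big(1-Y^t_{h+1}(f)\big)\Big)\prod_{f\ne e\text{ enters }w}\big(1-X^t_h(f)\big).
\end{align*}
The first factor is replaced by $1$ in $X_1^{t+1}$ and in $Y_k^{t+1}$. We apply \eqref{eq:cert} with $\varphi_h=1-(1-X_h^t)Y_h^t$.

The digraph $G$ converges locally to the tree in which each vertex has independent Poisson($d$) numbers of in-children and out-children. Hence the upper limit in the lemma is at most $\E\sum_hc_h(o)$, computed at the root $o$ of this tree, for any fixed $t$.

Consider $X_h^t(e)$ for $e$ entering $o$, and $Y_h^t(e)$ for $e$ leaving $o$. Each is a multi-affine function of initial values, with one value for each edge lying $t$ generations beyond $e$. By \eqref{eq:ME}, one step of the recursion replaces these values by independent variables with the same means. So $X^t_h(e)$ and $Y^t_h(e)$ are bounded martingales in $t$, with means $x_h$ and $y_h$, and they converge almost surely. The other variables on the edges at $o$ are polynomials in these, and they converge too. By bounded convergence, it suffices to estimate $\E c_h(o)$ for the limits $X,Y$.

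Fix $h$. Given the tree, take independent Bernoulli variables $\sigma_e$ of mean $X_h(e)$ for $e$ entering $o$, and $\tau_{e'}$ of mean $Y_{h+1}(e')$ for $e'$ leaving $o$. Let $\sigma=\max\sigma_e$ and $\tau=\max\tau_{e'}$, with $\sigma=1$ if $h=0$ and $\tau=1$ if $h=k$. Let $Z=\sum\tau_{e'}$, and write $\mathbf E$ for expectation given the tree. The recursion gives
\begin{align*}
1-\varphi_h(e)&=\mathbf E[(1-\sigma)\tau],\\
1-\varphi_{h+1}(e')&=\mathbf E\big[\tau_{e'}(1-\sigma\one_{Z=1})\big]\le\mathbf E\big[\tau-\sigma\one_{Z=1}\big].
\end{align*}
Therefore $c_h(o)\le\mathbf E[\sigma\one_{Z\ge2}]$ for $h<k$, and $c_k(o)\le\mathbf E\sigma$. After averaging over the tree, $\sigma$ has mean $g(x_h)$ and $Z$ is an independent Poisson variable of mean $dy_{h+1}$. By \eqref{eq:BH}, we get $\E\sum_hc_h(o)\le\rho_k(d)$.
\end{proof}

\subsection{Heights and decoupling}

Let $R=\F[s]/(s^k)$. Its ideals are the $s^hR$ with $0\le h\le k$, and $\dim s^hR=k-h$. Let $A$ be a square matrix over $\F$ indexed by a finite set $V$, and let $M=s-A$ act on $R^V$. For $P,Q\subset V$, set
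\[
\cK(P,Q)=\{u\in R^V:\ u_i=0\text{ for }i\in P,\ (Mu)_j=0\text{ for }j\notin Q\},\qquad\Psi(P,Q)=\dim\cK(P,Q).
\]
We call $(A,P,Q)$ a \emph{pinned system}, and the elements of $P$ and $Q$ its \emph{pins}.

For $u=\sum_{h<k}u^{(h)}s^h$, the equation $Mu=0$ says that $Au^{(0)}=0$ and $Au^{(h)}=u^{(h-1)}$ for $h\ge1$. Hence $\Psi(\emptyset,\emptyset)=\dim\ker A^k$. Adding a pin, or modifying one row of $A$, changes $\Psi$ by at most $k$.

The \emph{heights} $a_i,b_j\in\{0,\dots,k\}$ of a pinned system are defined by
\[
\{u_i:u\in\cK(P,Q)\}=s^{k-a_i}R,\qquad\{(Mu)_j:u\in\cK(P,Q\cup\{j\})\}=s^{b_j}R .
\]
Let $I$ and $J$ be two lists of indices. We say that $(I,J)$ is \emph{decoupled} if neither list has a repetition, $I$ avoids $P$, $J$ avoids $Q$, and
\begin{equation}\label{eq:dec}
\mathcal R:=\big\{(u_I,(Mu)_J):u\in\cK(P,Q\cup J)\big\}=\prod_{i\in I}s^{k-a_i}R\times\prod_{j\in J}s^{b_j}R .
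\end{equation}

Given $W\subset V$ and an integer $\Theta\ge1$, \emph{random pins from $W$} are drawn as follows. Take $\theta,\theta'$ independent and uniform in $\{0,\dots,\Theta-1\}$. Let $P$ and $Q$ be the sets of values of $\theta$ and $\theta'$ independent uniform samples from $W$.

\begin{lemma}[Decoupling]\label{lem:pin}
Let $A$ be any matrix, with random pins from $W$. Let $I,J$ be lists of further independent uniform samples from $W$, of total length at most $q$. Then
\[
\PP\big((I,J)\text{ is not decoupled}\big)\le\frac{C(q,k)}{\Theta}+\frac{C(q,k,\Theta)}{|W|}.
\]
\end{lemma}

\begin{proof}
Consider the function $(I',J')\mapsto\Psi(P\cup I',Q\cup J')$ on the discrete cube of sublists of $I$ and $J$. The dimension of an intersection of subspaces is a supermodular function of the family being intersected. So a second difference in two entries of $I$ is nonnegative, and a mixed second difference is nonpositive. A second difference in two entries of $J$ is nonnegative, unless these entries coincide, in which case it is at least $-k$.

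Let $f(\theta,\theta')$ be the conditional mean of $\Psi(P,Q)$ given $\theta,\theta'$. The conditional mean of a second difference on the cube is a second difference of $f$, at a fixed translate of $(\theta,\theta')$. The first differences of $f$ lie in $[-k,0]$ in the first variable and in $[0,k]$ in the second. Averaging over $\theta$ or $\theta'$ and telescoping, we find that each second difference on the cube has mean at most $k/\Theta$ in absolute value. By the sign properties, its absolute value has mean at most $k/\Theta+2k/|W|$. It is an integer, so this also bounds the probability that it is nonzero.

Thus, outside an event of the stated probability, our function is affine on the cube and all the samples are distinct. In that case, $\dim\mathcal R=\Psi(P,Q\cup J)-\Psi(P\cup I,Q)$. The intersections of $\mathcal R$ with the coordinate axes have dimensions
\[
\Psi(P\cup I\setminus\{i\},Q)-\Psi(P\cup I,Q)\qquad\text{and}\qquad\Psi(P\cup I,Q\cup\{j\})-\Psi(P\cup I,Q).
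\]
These add up to $\dim\mathcal R$, since the function is affine. So $\mathcal R$ is a product of ideals, and the definition of the heights identifies its factors.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $(I,J)$ be decoupled. In each of the following operations, the new edges carry arbitrary nonzero weights.
\begin{enumerate}
\item Add a vertex $o$ without a loop, whose out-neighbours lie in $I$ and whose in-neighbours lie in $J$. Define $\alpha,\beta$ by \eqref{eq:heights}. Then $a_o=\min(\alpha+1,k-\beta)$, and $\Psi$ changes by $1-(\alpha+\beta+1-k)_+$. The heights $a_i$ for unused $i\in I$, and $b_j$ for unused $j\in J$, do not change.
\item Add absent edges $j\to i$ forming a matching between $J$ and $I$. Then $\Psi$ decreases by the sum of $(a_i+b_j-k)_+$ over these edges.
\item Add a set $C$ of vertices with arbitrary edges among them, whose out-neighbours in $V$ lie in $I$ and whose in-neighbours in $V$ lie in $J$. Then $\Psi$ increases by at most $|C|$.
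\end{enumerate}
\end{lemma}

\begin{proof}
In all three cases we add unknowns $w$ (possibly none) and equations that involve only $(u_I,w)$. We also replace the equations $(Mu)_j=0$, $j\in J$, by $(Mu)_j=\ell_j(u_I,w)$ for some linear forms $\ell_j$. Let $\mathcal L$ be the space of pairs $(u_I,w)$ that satisfy the added equations and the conditions $u_i\in s^{k-a_i}R$ and $\ell_j(u_I,w)\in s^{b_j}R$.

By \eqref{eq:dec}, the map $(u,w)\mapsto(u_I,w)$ sends the new solution space onto $\mathcal L$. Its kernel is $\cK(P\cup I,Q)$, of dimension $\Psi-\sum_Ia_i$. So $\Psi$ changes by $\dim\mathcal L-\sum_Ia_i$.

In case (1), the conditions are $w\in s^\beta R$ and $sw=\sum_iA_{oi}u_i$. The last sum ranges over $s^{k-\alpha}R$, with fibres of dimension $\sum_Ia_i-\alpha$. So $w$ ranges over an ideal of dimension $a_o=\min(\alpha+1,k-\beta)$, and $\Psi$ changes by $a_o-\alpha$. The unused coordinates in \eqref{eq:dec} take no part in these conditions, so their ranges are unchanged.

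In case (2), each $u_i$ is confined to $s^{k-a_i}R\cap s^{b_j}R$, which has dimension $a_i-(a_i+b_j-k)_+$.

In case (3), once $u_I$ is given, $w$ is determined up to the kernel of $s-A[C]$ on $R^C$. This kernel has dimension $\dim\ker A[C]^k\le|C|$.
\end{proof}

\subsection{Proof of Theorem \ref{th:rank}}

The rows of $A_n$ are independent, and changing one of them changes $\rank(A_n^k)$ by at most $k$. By the bounded differences inequality and Lemma \ref{lem:upper}, it remains to prove that
\begin{equation}\label{eq:goal}
\limsup_n n^{-1}\E\dim\ker A_n^k\le1-\rho_k(d).
\end{equation}

For $d<m\le n$, let $\Sigma_m$ be the following pinned system. Its index set $V_m$ is a uniform $m$-subset of $[n]$. Its edges are present independently with probability $d/m$ and carry the weights from $\Xi_n$. It has random pins from $V_m$. Put $\phi(m)=\E\Psi(\Sigma_m)$, so that $|\phi(n)-\E\dim\ker A_n^k|\le2k\Theta$. In this proof, $o(1)$ denotes a quantity that tends to zero when first $m\to\infty$ and then $\Theta\to\infty$, uniformly in $n>m$, $\F$ and $\Xi_n$.

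\emph{Step 1: the increments of $\phi$.} Let $\Gamma$ be defined like $\Sigma_m$, but with edge probability $d/(m+1)$. For $h\in[k]$, let $x_h$ be the fraction of its vertices with $a_i\ge h$, and $y_h$ the fraction with $b_j\ge k+1-h$.

Form $\Gamma^+$ by adding a uniform vertex $o\notin V_m$, with edges of probability $d/(m+1)$. This has the law of $\Sigma_{m+1}$ with a uniformly marked vertex, except that the pins avoid $o$. The two can be coupled so that they differ with probability $O(\Theta/m)$, and then only in the pins. Hence $\phi(m+1)=\E\Psi(\Gamma^+)+o(1)$.

The lists of neighbours of $o$ have tight lengths. Given these lengths, they are within $o(1)$ in total variation of independent uniform samples. So Lemmas \ref{lem:pin} and \ref{lem:glue}(1) apply with probability $1-o(1)$, and in every case $|\Psi(\Gamma^+)-\Psi(\Gamma)|\le2k$. Given $\Gamma$, the variables $\alpha$ and $\beta$ are independent, with
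\[
\PP(\alpha\ge h\mid\Gamma)=g(x_h)+O(1/m),\qquad\PP(\beta\ge k-h\mid\Gamma)=g(y_{h+1})+O(1/m)
\]
for $0\le h\le k$. Since $(\alpha+\beta+1-k)_+=\sum_{h=0}^k\one_{\alpha\ge h}\one_{\beta\ge k-h}$, we obtain
\[
\phi(m+1)=\E\Psi(\Gamma)+1-\E\sum_{h=0}^kg(x_h)g(y_{h+1})+o(1).
\]

On the other hand, $\Sigma_m$ is obtained from $\Gamma$ by adding each absent edge with probability $d/(m(m+1-d))$. Up to $o(1)$ in total variation, this adds a Poisson($d$) number of edges with independent uniform endpoints. The number of added edges has a bounded second moment, and each changes $\Psi$ by at most $k$. By Lemmas \ref{lem:pin} and \ref{lem:glue}(2),
\[
\phi(m)=\E\Psi(\Gamma)-d\,\E\sum_{h=1}^kx_hy_h+o(1).
\]
Subtracting, we get
\begin{equation}\label{eq:incr}
\phi(m+1)-\phi(m)=1-\E\cB(x,y)+o(1).
\end{equation}

\emph{Step 2: the Master Equations.} Let $x^+,y^+$ be the corresponding fractions in $\Gamma^+$. Append one more uniform sample to each list of neighbours of $o$. By Lemmas \ref{lem:pin} and \ref{lem:glue}(1), the heights of these two samples are unchanged by the addition of $o$, with probability $1-o(1)$. Hence $\E|x_h^+-x_h|+\E|y_h^+-y_h|=o(1)$.

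Put $D_h(x,y)=x_h-g(x_{h-1})e^{-dy_h}$, a bounded Lipschitz function. Since $o$ is a uniform vertex of $\Sigma_{m+1}$ in the coupling above,
\[
\E\big[\one_{a_o\ge h}D_h(x^+,y^+)\big]=\E\big[x_h^+D_h(x^+,y^+)\big]+o(1)=\E\big[x_hD_h(x,y)\big]+o(1).
\]
By Lemma \ref{lem:glue}(1), the left-hand side also equals
\[
\E\big[\one_{\alpha\ge h-1}\one_{\beta\le k-h}D_h(x,y)\big]+o(1)=\E\big[g(x_{h-1})e^{-dy_h}D_h(x,y)\big]+o(1).
\]
Therefore $\E D_h(x,y)^2=o(1)$ for every $h\in[k]$.

\emph{Step 3: conclusion.} By \eqref{eq:BH}, we have $\cB\ge\rho_k(d)$ on the set where all the $D_h$ vanish. By compactness, for each $\eta>0$ there is a constant $C$ such that $\cB\ge\rho_k(d)-\eta-C\sum_hD_h^2$ on $[0,1]^{2k}$. So \eqref{eq:incr} gives $\phi(m+1)-\phi(m)\le1-\rho_k(d)+o(1)$. We sum over $m$ from a large constant to $n-1$, and let $n\to\infty$ and then $\Theta\to\infty$. This proves \eqref{eq:goal}. \qed

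\section{Absence of long Jordan blocks}\label{sec:long}

Since $\mult(A_n)\ge\dim\ker A_n^k$ for every $k$, Theorem \ref{th:rank} gives the lower bound in Theorem \ref{th:mult}. The upper bound is trivial for $d\le1$, so we now assume that $d>1$.

In this section $M=s-A$ is a matrix over $\F(s)$. For sets $S,T$ of the same size, $M^{S,T}$ is the determinant obtained by deleting the rows in $S$ and the columns in $T$. The Smith normal form of $M$ gives
\begin{equation}\label{eq:smith}
\delta_r(M):=\min_{|S|=|T|=r}\ord M^{S,T}=\sum_{i>r}\lambda_i .
\end{equation}
Theorem \ref{th:rank} controls $\delta_r$ when $r$ is a small multiple of $n$, and we need $\delta_0=\mult(A)$. We set aside a small linear number of paths of $G$, and put them back one at a time. Each of them gives a chance to lower $r$ by one at a small cost.

\subsection{Approximate null vectors are spread out}

Let $\gamma\in(0,1/e)$ be a small constant, and let $U\subset[n]$ be a deterministic set with $|U|\le\gamma n/2$. A set $S\subset[n]$ with $\log n\le|S|\le\gamma n$ is a \emph{trap} if
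\begin{itemize}
\item[(i)] at most $\gamma|S|/\log(n/|S|)$ vertices of $S$ have no out-neighbour in $S$;
\item[(ii)] no vertex outside $U\cup S$ has exactly one out-neighbour in $S$.
\end{itemize}
A set $V\supset[n]\setminus U$ is \emph{good} if it contains no trap, either for $G$ or for $G$ with its edges reversed. This depends only on the subgraph induced by $V$. If $[n]$ is good, then so is every such $V$.

\begin{lemma}\label{lem:trap}
There is $\gamma=\gamma(d)>0$ such that $[n]$ is good w.h.p.
\end{lemma}

\begin{proof}
Fix $S$ of size $\sigma$, and put $\eta=\gamma/\log(n/\sigma)\le\gamma$. Conditions (i) and (ii) concern different rows, so they are independent. If $d\gamma<1$, the probability of (i) is at most
\[
\binom{\sigma}{\lfloor\eta\sigma\rfloor}\Big(\frac{d\sigma}n\Big)^{\sigma-\eta\sigma}\le\Big(\frac e\gamma\Big)^{\gamma\sigma}e^{\gamma\sigma}\Big(\frac{d\sigma}n\Big)^\sigma .
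\]
A given vertex has exactly one out-neighbour in $S$ with probability at least $(d\sigma/n)(1-d\gamma)$. So (ii) has probability at most $\exp(-d\sigma(1-d\gamma)(1-2\gamma))$. There are at most $(en/\sigma)^\sigma$ choices of $S$. Hence the expected number of traps of size $\sigma$ is at most $c_\gamma^\sigma$, where $c_\gamma\to de^{1-d}<1$ as $\gamma\to0$. We fix $\gamma$ with $c_\gamma<1$ and sum over $\sigma\ge\log n$. The reversed digraph has the same law.
\end{proof}

For real $0<r\le n$, define the nonincreasing function
\[
L(r)=\Big\lceil\frac4\gamma\log^2\frac{en}r\Big\rceil .
\]

\begin{lemma}\label{lem:spread}
Let $n$ be large, let $V$ be good, and let $M=s-A_n[V]$. Let $r\ge1$ and $L=L(r)$. Suppose that $u\in\F(s)^V$ has all coordinates of order at least $0$, and at least $r$ coordinates of order $0$. If all coordinates of $Mu$ have order greater than $L$, then $\ord u_i\le L$ for more than $\gamma n$ indices $i$. The same holds for $M^{\mathsf T}$.
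\end{lemma}

\begin{proof}
Write $A=A_n[V]$ and $S_h=\{i:\ord u_i\le h\}$. For $0\le h\le L$ and $j\in V$,
\begin{equation}\label{eq:row}
su_j\equiv\sum_{i\in S_h}A_{ji}u_i\pmod{s^{h+1}}.
\end{equation}
Restrict to $j\in S_h$ and multiply by the adjugate of $s-A[S_h]$. As $u$ has a coordinate of order $0$, we find that $s^{h+1}$ divides $\det(s-A[S_h])$. This polynomial is monic of degree $|S_h|$, so $|S_h|\ge h+1$. Put $\ell=\log(en/r)\ge1$. Let $h_0=0$ if $r\ge\log n$, and $h_0=\lceil\log n\rceil$ otherwise. In both cases, $h_0\le3\ell$ and $|S_{h_0}|\ge\max(r,\log n)$.

By \eqref{eq:row}, every vertex of $S_{h-1}$ has an out-neighbour in $S_h$, and no vertex of $V\setminus S_h$ has exactly one. Suppose that $|S_L|\le\gamma n$. For $h_0<h\le L$ the set $S_h$ satisfies (ii) but is not a trap, so $|S_h\setminus S_{h-1}|\ge\gamma|S_h|/\ell$. Consequently
\[
|S_L|\ge r\exp\big(\gamma(L-h_0)/\ell\big)\ge re^{\ell}>n,
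\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $V,M,r,L$ be as in Lemma \ref{lem:spread}, and assume that $\lambda_r>2L$ for the matrix $A_n[V]$. Then at least $\gamma^2n^2/4$ pairs $(j,i)\in([n]\setminus U)^2$ have the following property: there are sets $S\ni j$ and $T\ni i$ of size $r$ with $\ord M^{S,T}\le\delta_r(M)+2L$.
\end{lemma}

\begin{proof}
Let $S$ be any set of size $r$ such that $\omega:=\min_T\ord M^{S,T}\le\delta_r+L$, and let $T_0$ attain this minimum. Define $u$ by $u_t=1$ for $t\in T_0$ and $(Mu)_l=0$ for $l\notin S$. By Cramer's rule, for $i\notin T_0$ and $l\in S$,
\[
u_i=\sum_{t\in T_0}\pm\frac{M^{S,\,T_0\cup\{i\}\setminus\{t\}}}{M^{S,T_0}},\qquad
(Mu)_l=\sum_{t\in T_0}\pm\frac{M^{S\setminus\{l\},\,T_0\setminus\{t\}}}{M^{S,T_0}} .
\]
Thus $\ord u_i\ge0$, and $\ord(Mu)_l\ge\delta_{r-1}-\omega\ge\lambda_r-L>L$. By Lemma \ref{lem:spread} and the first formula, more than $\gamma n$ indices $i$ belong to some $T$ with $\ord M^{S,T}\le\omega+L$.

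Apply this first to $M^{\mathsf T}$, starting from a minor of order $\delta_r$. We get more than $\gamma n$ indices $j$, each belonging to a set $S$ with $\min_T\ord M^{S,T}\le\delta_r+L$. Then apply it to $M$ and each of these sets $S$. At most $\gamma n/2$ of the indices found at either stage lie in $U$.
\end{proof}

\subsection{Attaching one path}

Let $D\ge2$. Let $z_1\to\dots\to z_D$ be a directed path on new vertices. We attach it to $V$ by two edges $j\to z_1$ and $z_m\to i$, where $j,i\in[n]\setminus U$ and $m\in[D]$ are independent and uniform. The weights may be any nonzero elements of $\F$, and may depend on $(j,m,i)$. Let $M'$ be the resulting enlargement of $M=s-A_n[V]$, and put $\kappa=\gamma^2/8$.

\begin{lemma}\label{lem:step}
Let $n$ be large, let $V$ be good, and let $0\le r\le|V|$.
\begin{enumerate}
\item[(a)] We always have $\delta_{r+1}(M')\le\delta_r(M)+D$.
\item[(b)] With probability at least $1-1/D$, we have $\delta_r(M')\le\delta_r(M)+D$.
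\item[(c)] If $r\ge1$, then with probability at least $\kappa$ we have $\delta_{r-1}(M')\le\delta_r(M)+D+2L(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S,T\subset V$ have the same size. Deleting also the row and the column $z_1$ leaves a block triangular matrix, whose determinant is $s^{D-1}M^{S,T}$. This gives (a).

The entry $(z_1,z_m)$ of the inverse of the path block is a nonzero multiple of $s^{-m}$. So the Schur complement formula gives, for some $c\in\F\setminus\{0\}$,
\begin{equation}\label{eq:schur}
(M')^{S,T}=s^DM^{S,T}+c\,s^{D-m}M^{S\cup\{j\},\,T\cup\{i\}},
\end{equation}
where the last term is absent if $j\in S$ or $i\in T$. Fix $S,T,j,i$ such that one of the two minors on the right is nonzero. Then the two terms have the same order for at most one value of $m$. For every other $m$, the order of the sum is the smaller of the two orders. Taking $(S,T)$ optimal in \eqref{eq:smith} gives (b).

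If $\lambda_r\le2L(r)$, then $\delta_{r-1}(M)\le\delta_r(M)+2L(r)$, and (c) follows from (b) at $r-1$. Otherwise, with probability at least $\gamma^2/4$, the pair $(j,i)$ is one of those in Lemma \ref{lem:pairs}. We apply \eqref{eq:schur} to $S\setminus\{j\}$ and $T\setminus\{i\}$. Its last term has order at most $D+\delta_r(M)+2L(r)$, and at least half of the values of $m$ avoid cancellation.
\end{proof}

\subsection{Proof of Theorem \ref{th:mult}}

Fix $D\ge4/\kappa$ such that $\chi:=(1-\kappa/4)^D\le1/4$. Then take $\eps>0$ with $\eps\le\gamma/2$, $2\eps d<1$ and $(1-\eps)d>1$. Let $U=\{1,\dots,\lfloor\eps n\rfloor\}$ and $W=[n]\setminus U$.

\emph{Step 1: setting paths aside.} Consider the weakly connected components of the digraph induced by $U$. Call one \emph{eligible} if it is a directed path $z_1\to\dots\to z_D$, it receives exactly one edge from $W$, this edge ends at $z_1$, and it sends exactly one edge to $W$. By the second moment method, there are w.h.p.\ at least $cn$ eligible components, for some $c=c(d,D,\eps)>0$. We work on this event. Let $N$ be the largest multiple of $D$ not exceeding $cn$, and select the first $N$ eligible components, in the order of their least vertices. Note that $DN\le\eps n$.

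We condition on the digraph induced by $U$ and on the set of selected components. For each vertex of $U$ in an unselected component, we also condition on its numbers of in-neighbours and out-neighbours in $W$. The following objects remain independent:
\begin{itemize}
\item the digraph induced by $W$, which keeps its original law;
\item the in- and out-neighbourhoods in $W$ of the vertices of the unselected components, which are uniform subsets of the given sizes;
\item the triples $(j,m,i)$ of the selected paths, each uniform in $W\times[D]\times W$.
\end{itemize}
Let $V_0$ be the complement of the selected paths. Let $V_t$ consist of $V_0$ and the first $t$ selected paths, and put $M_t=s-A_n[V_t]$. Thus $V_N=[n]$ and $|V_0|=n-DN$.

\emph{Step 2: the starting point.} Let $r_0=N/D$, and fix an integer $k\ge2D/c$, so that $n/r_0\le k$ for large $n$. The Jordan blocks of $A_n[V_0]$ satisfy $\lambda_{r_0+1}\le k$. Hence $\delta_{r_0}(M_0)\le\dim\ker A_n[V_0]^k$.

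To estimate this dimension, start from $A_n[W]$ with random pins from $W$, and add the unselected components $C$ one at a time. Let $e(C)$ be the number of edges between $C$ and $W$. Adding $C$ increases $\Psi$ by at most $|C|+ke(C)$ in every case. By Lemma \ref{lem:glue}(3), the increase is at most $|C|$ if the lists of out-neighbours and in-neighbours of $C$ in $W$ are decoupled.

The current matrix, the pins and these lists are conditionally independent. So if $e(C)\le q$, Lemma \ref{lem:pin} shows that decoupling fails with probability at most $C(q,k)/\Theta+O(1/n)$. Since $2\eps d<1$, the graph underlying the digraph on $U$ is subcritical. Hence $\E\sum_C|C|^2=O(n)$ and $\E\sum_Ce(C)^2=O(n)$. It follows that
\[
\limsup_n\frac1n\,\E\Big(\dim\ker A_n[V_0]^k-\dim\ker A_n[W]^k-|V_0\setminus W|\Big)_+\le\frac{qC(q,k)k}{\Theta}+O\Big(\frac kq\Big).
\]
Letting $\Theta\to\infty$ and then $q\to\infty$, we see that the left-hand side is zero.

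The matrix $A_n[W]$ is as in Definition \ref{def:model}, with size $|W|$ and mean degree $(1-\eps)d+O(1/n)$. The correction $O(1/n)$ affects a bounded expected number of edges, so Theorem \ref{th:rank} applies. As $\rho_k\ge\Lambda$, we obtain
\begin{equation}\label{eq:start}
\delta_{r_0}(M_0)\le|V_0|-(1-\eps)\Lambda\big((1-\eps)d\big)\,n+o_{\PP}(n).
\end{equation}

\emph{Step 3: the walk.} Put $f_t=\lfloor(N-t)/D\rfloor$, so that $r_0=f_0$ and $f_N=0$. Given $r_t$, attach the next path and consider the inequalities of Lemma \ref{lem:step} with $M=M_t$, $M'=M_{t+1}$ and $r=r_t$. Define
\[
r_{t+1}=\begin{cases}r_t-1&\text{if }r_t>f_{t+1}\text{ and the inequality in (c) holds},\\ r_t&\text{otherwise, if the inequality in (b) holds},\\ r_t+1&\text{in the remaining case}.\end{cases}
\]
If $V_t$ is not good, we proceed as if both inequalities held. We always have $f_t\le r_t\le\eps n$, and a downward step occurs only when $r_t\ge f_{t+1}+1\ge(N-t)/D$. Therefore, if $[n]$ is good,
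\begin{equation}\label{eq:cost}
\delta_{r_N}(M_N)\le\delta_{r_0}(M_0)+DN+2\sum_{t=1}^NL(t/D)\le\delta_{r_0}(M_0)+DN+C_d\,\eps\log^2(eD/\eps)\,n .
\end{equation}

We claim that $r_N=0$ with probability close to one. Let $Y_t=2^{r_t-f_t}-1$ and $Y_t'=2^{r_t-f_{t+1}}-1$. Then $Y'_t=2Y_t+1$ if $D$ divides $t$, and $Y_t'=Y_t$ otherwise. By Lemma \ref{lem:step}, the conditional mean of $2^{r_{t+1}-r_t}$ given the past is at most $1-\kappa/2+1/D\le1-\kappa/4$ when $Y'_t>0$. It is at most $1+1/D$ when $Y_t'=0$. Hence
\[
\E Y_{t+1}\le(1-\kappa/4)\,\E Y_t'+1/D .
\]
Iterating this $D$ times from a multiple $t$ of $D$ gives
\[
\E Y_{t+D}\le\chi\,(2\E Y_t+1)+\frac4{\kappa D}.
\]
Since $Y_0=0$ and $\chi\le1/4$, we conclude that
\begin{equation}\label{eq:end}
\PP(r_N>0)\le\E Y_N\le2\chi+\frac8{\kappa D}.
\end{equation}

\emph{Step 4: conclusion.} If $r_N=0$ and $[n]$ is good, then \eqref{eq:start} and \eqref{eq:cost} give
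\[
\frac1n\mult(A_n)\le1-(1-\eps)\Lambda\big((1-\eps)d\big)+C_d\,\eps\log^2(eD/\eps)+o_{\PP}(1).
\]
Let $\eta>0$. By the continuity of $\Lambda$ (Proposition \ref{prop:var}), we can choose $\eps$, depending on $D$ and $\eta$, so that the deterministic part of this bound is less than $1-\Lambda(d)+\eta$. Lemma \ref{lem:trap} and \eqref{eq:end} then yield
\[
\limsup_n\PP\Big(\frac1n\mult(A_n)>1-\Lambda(d)+\eta\Big)\le2(1-\kappa/4)^D+\frac8{\kappa D}.
\]
The constant $\kappa$ depends only on $d$. Letting $D\to\infty$ completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:atom}}

Let $d>0$, and regard $B_n$ as a complex matrix. Pass to a subsequence along which the convergences in Theorems \ref{th:SSS} and \ref{th:mult} hold almost surely. Since $\{0\}$ is closed, $\mu_d(\{0\})\ge1-\Lambda(d)$.

For the converse, we must check that small nonzero eigenvalues do not add to the atom. We use the integrality argument of L\"uck \cite{Luck}. The product of the nonzero eigenvalues $z_i$ of $B_n$ is, up to sign, a nonzero coefficient of its characteristic polynomial. Its modulus is therefore at least one. For $0<\eta<1$, this and Schur's inequality give
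\[
\#\{i:0<|z_i|<\eta\}\,\log\frac1\eta\le\sum_i\log_+|z_i|\le\frac12\sum_i|z_i|^2\le\frac12\sum_{i,j}(B_n)_{ij}.
\]
The last sum is $(d+o(1))n$ almost surely. Since the disc $\{|z|<\eta\}$ is open,
\[
\mu_d(\{0\})\le\mu_d(\{|z|<\eta\})\le1-\Lambda(d)+\frac d{2\log(1/\eta)} .
\]
Letting $\eta\downarrow0$ proves the corollary. \qed

\end{document}
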